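\documentclass{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{microtype}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\numberwithin{thm}{section}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\co}{\colon\thinspace}
\newcommand{\mb}[1]{\mathbb{#1}}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\cS}{\underline{\mb S}}
\newcommand{\modmod}{/\mkern-6mu/}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\Cotor}{Cotor}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\Sq}{Sq}
\DeclareMathOperator*{\colim}{colim}

\title{Page-turning and the commutativity of Moore spectra}
\author{Claude}
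\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
  We prove that there is a constant $C$ such that the Moore spectrum $\mb S/2^q$ is an $\mb E_n$-ring whenever $q \geq n + C$. This was predicted by Burklund, whose construction requires $q \geq \frac{3}{2}(n+1)$.

  The proof adapts Lawson's page-turning construction to multiplicative obstruction theory. Coherences of high arity are allowed to lie further along a filtration, so an obstruction only has to vanish after being pushed forward. We show that the total distance travelled is linear in the arity, at a rate independent of $n$.
\end{abstract}

\section{Introduction}

The ring $\mb Z/2^q$ is commutative, but the Moore spectrum $\mb S/2^q$ is never an $\mb E_\infty$-ring \cite{MNN}, and $\mb S/2$ has no unital multiplication at all. For a long time only finite amounts of associativity were known to exist \cite{Oka,Bha,BK}. Burklund then proved that $\mb S/2^q$ is an $\mb E_n$-ring as soon as
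\[
  q \geq \tfrac{3}{2}(n+1)
\]
\cite[Theorem 1.2]{Bur}. He lifts the problem to a deformation of the category of spectra in which the obstruction groups are zero, and the factor $\frac32$ comes from the slope of the Adams vanishing line. At the end of his introduction he predicts that this bound can be replaced by $n + O(1)$. See \cite{Wil} for a recent account of what is known.

This paper proves the prediction. Theorem~\ref{thm:main} gives a constant $C$ such that $\mb S/2^q$ is an $\mb E_n$-ring for all $n \geq 1$ and all
\[
  q \geq n + C.
\]
In this range we construct something stronger: a map of $\mb E_{n+1}$-rings $\mb S[z] \to \mb S_{(2)}$ that sends $z$ to $2^q$. Our constant is effective but very large. We do not claim that the coefficient of $n$ is optimal, and we do not consider odd primes.

The method comes from Lawson's \emph{successor} of a filtered space $X$ \cite{Law}. This is a space $X^\dag$ whose $m$-cells are drawn from the $m$th stage of $X$. Its group $\pi_m$ is the image of $\pi_m X^m \to \pi_m X^{m+1}$, so classes that die one stage later are invisible to it. The construction is also lax monoidal. We use this idea in two ways: to place the $m$th stable stem in filtration $m$, and to organize an obstruction theory in which arity takes the place of dimension. The proofs do not depend on the theorems of \cite{Law}.

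\subsection{Summary}

We begin with a filtered $\mb E_\infty$-ring
\[
  \dots \xrightarrow{\tau} A^2 \xrightarrow{\tau} A^1 \xrightarrow{\tau} A^0 = \mb S
\]
in which $2$ lifts to a class $v$ of weight $1$. The obstruction of arity $r$ to extending $z \mapsto v^q$ to an $\mb E_N$-map has weight $qr$, and is defined on a complex of dimension less than $N(r-1)$. If $A/v$ had a vanishing line of slope $1$, then for $q$ slightly larger than $N$ the obstruction would be highly divisible by $v$. For odd $N$ such an obstruction dies after a few applications of $\tau$, and on average the number needed is bounded. This would prove the theorem.

However, $A/v$ has no such line. The iterated Dyer--Lashof operations $h_j = Q_1^j v$ have weight $2^j$ and degree $2^j - 1$, so each lies just below it. In arities near $2^j$ we have to remove $h_1,\dots,h_{j+2}$. If doing so uses up $\kappa$ units of weight, it adds about $\kappa/2^j$ to the value of $q$. A cost linear in $2^j$ would therefore give an unbounded total.

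Most of our work goes into showing that the cost is $O(2^j/j^2)$. There are three ingredients.
\begin{itemize}
\item In the filtered ring attached to Ravenel's spectrum $X(4)$, the relation $\eta\nu = 0$ forces $\tau^2 h_j^4 = 0$ in homology for every $j$.
\item Near weight $w$, this filtered ring is within $O(w/\log^3 w)$ stages of the Whitehead tower of the sphere. This follows by keeping track of constants in the first steps of the proof of the nilpotence theorem.
\item After inverting $h_j$ and completing at its predecessors, one has $2 = 0$. There, relations in homology imply relations in homotopy.
\end{itemize}

\subsection{Outline}

Section~\ref{sec:filtered} constructs $A$ and proves the statement about $v$-divisible classes, Proposition~\ref{prop:lookahead}.

Section~\ref{sec:koszul} builds finite modules that kill the classes $h_j$, and studies the associated localizations. Relating vanishing lines to free algebras in this way follows Galatius--Kupers--Randal-Williams \cite{GKRW}. The modules are spherical analogues of the Smith--Toda complexes of \cite{RW}. The free $\mb E_\infty$-ring on $v$ is also used as a universal example in \cite{Wil}.

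Section~\ref{sec:adams} contains the estimate for $X(4)$. Its arguments are quantitative forms of those of Nishida \cite{Nis}, Devinatz--Hopkins--Smith \cite{DHS}, and Hopkins--Palmieri--Smith \cite{HPS}.

Section~\ref{sec:nilpotence} combines the three ingredients in Theorem~\ref{thm:cost}, and Section~\ref{sec:arity} makes the result multiplicative. Section~\ref{sec:moore} runs the obstruction theory.

\subsection{Conventions}

All spectra are $2$-local, $H_*$ denotes mod $2$ homology, and logarithms are to base $2$. A \emph{ring} is an $\mb E_\infty$-ring unless we say otherwise. For a real number $d$, a spectrum is \emph{$d$-connective} if $\pi_i$ vanishes for $i < d$. A spectrum has \emph{finite type} if it is bounded below and its homotopy groups are finitely generated over $\mb Z_{(2)}$. The connectivity of such a spectrum can be read off from $H_*$.

\section{Filtered rings}
\label{sec:filtered}

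\subsection{Weights and vanishing lines}

A graded spectrum $X$ has a component $X^w$ for each \emph{weight} $w \in \mb Z$, and its shifts are given by $X(k)^w = X^{w-k}$. A filtered spectrum has, in addition, maps $\tau\co X^{w+1} \to X^w$. Equivalently, it is a graded module over $\mb S[\tau]$, with $\tau$ in weight $-1$. A filtered ring is thus in particular a graded ring, with the same modules. We write $\cS$ for the constant filtered ring with value $\mb S$.

If $P$ is a graded ring, we call the module $\Sigma^d P(w)$ a \emph{cell} of degree $d$ and weight $w$.

\begin{defn}
  A graded spectrum $X$ \emph{vanishes below $(\mu,c)$} if $X^w$ is $(\mu w - c)$-connective for all $w$.

  We write $\mc C_P(\mu,c)$ for the smallest class of $P$-modules that is closed under colimits and extensions and contains the cells with $d \geq \mu w - c$.
\end{defn}

\begin{lem}
  \label{lem:tensor}
  Suppose that $M$ is in $\mc C_P(\mu,c)$. If $M'$ is in $\mc C_P(\mu,c')$, then $M \otimes_P M'$ is in $\mc C_P(\mu,c+c')$. If $M'$ vanishes below $(\mu,c')$, then $M \otimes_P M'$ vanishes below $(\mu,c+c')$.
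\end{lem}

\begin{proof}
  Both statements hold when $M$ is a cell, and both are preserved by colimits and extensions in $M$.
\end{proof}

Given a module map $M \to P$, we can \emph{cone it off} to obtain the ring
\[
  P \modmod M = P \otimes_{\Sym_P(M)} P.
\]
A ring map $P \to P'$, together with a $P$-linear nullhomotopy of $M \to P'$, gives a ring map $P \modmod M \to P'$. The module $P \modmod M$ has an exhaustive increasing filtration that begins with $P \to P/M$ and has quotients $\Sym^i_P(\Sigma M)$.

\subsection{Saturation}

\begin{defn}
  A filtered ring $P$ with a map to $\cS$ is \emph{saturated} if, for each $w$, the fiber of $P^w \to \mb S$ has no homotopy in degrees $w-1$ and above.
\end{defn}

\begin{lem}
  \label{lem:saturated}
  Suppose that $P$ is saturated.
  \begin{enumerate}
  \item If $Y$ is $w$-connective, then $\Map(Y,P^w) \to \Map(Y,\mb S)$ is an equivalence. In particular, there are unique maps $\tau_{\geq w} \mb S \to P^w$ over $\mb S$, and they are compatible as $w$ varies.
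  \item Suppose that $P' \to P$ is a map of graded rings, and that a map $M \to M'$ of $P'$-modules is formed by attaching finitely many cells with $d \geq w$. Then $M \to M'$ has the left lifting property against $P \to \cS$.
  \end{enumerate}
\end{lem}

\begin{proof}
  The cofiber of $P^w \to \mb S$ has no homotopy in degrees $w$ and above, which gives (1). The obstruction to lifting over a cell lies in $\pi_{d-1} \fib(P^w \to \mb S)$, which gives (2).
\end{proof}

Let $F$ be the free graded ring on a class $v$ of degree $0$ and weight $1$. We map it to $\cS$ by sending $v$ to $2$.

\begin{prop}
  \label{prop:A}
  The map $F \to \cS$ factors through a saturated filtered ring $A$ that lies in $\mc C_F(\mu,0)$ for all $0 \leq \mu \leq 1$. We have $A^w \simeq \mb S$ for $w \leq 0$, and $\tau v = 2$.
\end{prop}

\begin{proof}
  Start with $F[\tau] = \bigoplus_{k \geq 0} F(-k)$. Given a filtered ring $P$ over $\cS$, cone off all classes in $\pi_{d-1}\fib(P^w \to \mb S)$ with $d \geq \max(w,0)$. This produces a new filtered ring over $\cS$. Repeat countably many times, and let $A$ be the colimit.

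  The condition $d \geq \max(w,0)$ is preserved by tensor products of cells. The filtration by symmetric powers therefore shows that $A$ is built, under colimits and extensions, from $F$-cells that satisfy it. Hence $A$ lies in $\mc C_F(\mu,0)$, and each $A^w$ is connective.

  By construction $\pi_{d-1}\fib(A^w \to \mb S) = 0$ for $d \geq \max(w,0)$. Together with connectivity, this shows that $A$ is saturated and that $A^w \simeq \mb S$ for $w \leq 0$. The relation $\tau v = 2$ holds because it takes place in $A^0$.
\end{proof}

\begin{rmk}
  The sequence $A^0 \xrightarrow{v} A^1 \xrightarrow{v} \cdots$ maps to the sequence $\mb S \xrightarrow{2} \mb S \xrightarrow{2} \cdots$. Lawson characterizes the weight truncation, whose colimit is the successor, by two conditions \cite[\S 3]{Law}. Saturation is one of them. The other would say here that $A/v$ vanishes below $(1,0)$.
\end{rmk}

\subsection{Looking ahead on torsion complexes}

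We will use a theorem of Mathew \cite{Mat}: there is an integer $c_0 \geq 0$ such that the identity of $\tau_{[1,2k]}\mb S$ is killed by $2^{k+c_0}$ for all $k$. Set $c_1 = 2 + 2c_0$.

\begin{prop}
  \label{prop:lookahead}
  Let $K$ be a finite spectrum whose integral homology is killed by $2^e$, where $e \geq 1$. Let $M$ be an $A$-module such that $v\co [K,M^w] \to [K,M^{w+1}]$ is surjective for all $w \geq w_0$. Then the map
  \[
    \tau^{c_1 e}\co [K, M^{w_0 + c_1 e}] \to [K, M^{w_0}]
  \]
  is zero.
\end{prop}

\begin{proof}
  Write $\lambda = c_1 e$ and $V = [K,M^{w_0}]$. By the surjectivity hypothesis, the image of $\tau^i$ in $V$ is $\tau^i v^i V = 2^i V$ for every $i \geq 0$.

  The spectrum $\tau_{\leq \lambda}\mb S \otimes K$ is an extension of $\mb Z \otimes K$ by $\tau_{[1,\lambda]}\mb S \otimes K$. The identities of these are killed by $2^e$ and $2^{\lambda/2 + c_0}$ respectively, and $e + \lambda/2 + c_0 \leq \lambda$. Therefore $2^\lambda\co K \to K$ lifts to $\tau_{\geq \lambda+1}\mb S \otimes K$. By Lemma~\ref{lem:saturated}, for $f \in V$ we can write $2^\lambda f$ as a composite
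  \[
    K \to \tau_{\geq \lambda+1}\mb S \otimes K \to A^{\lambda+1} \otimes M^{w_0} \to M^{w_0+\lambda+1} \xrightarrow{\tau^{\lambda+1}} M^{w_0}.
  \]
  It follows that $2^\lambda V = 2^{\lambda+1}V$. Since $K$ is finite and torsion, $V$ is killed by some power of $2$, and so $2^\lambda V = 0$.
\end{proof}

The distance $c_1e$ does not depend on the dimension of $K$. This is why our final constant will not depend on $n$.

\section{Koszul modules}
\label{sec:koszul}

\subsection{Free rings}

We use lower indices for Dyer--Lashof operations, so that $Q_i$ doubles weight and sends degree $d$ to degree $2d+i$. The homology of the free ring on a class $x$ is polynomial on the classes $Q_{i_1}\cdots Q_{i_k}x$ with $k \geq 0$ and $1 \leq i_1 \leq \dots \leq i_k$ \cite{CLM}.

The group $\pi_1 F^2 = \pi_1 \Sigma^\infty_+ B\Sigma_2$ contains a class $\alpha$ with Hurewicz image $Q_1 v$. Let $E$ be the free graded ring on a class $\alpha$ of degree $1$ and weight $2$, so that we have maps $E \to F \to A$. Define
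\[
  h_j = Q_1^{j-1}\alpha \in H_{2^j-1}(E^{2^j}), \qquad j \geq 1.
\]
We use the same names for the images of these classes in any $E$-algebra.

If weight exceeds degree by $s$ on a class $x$, then it does so by $2s-i$ on $Q_i x$. Therefore
\begin{equation}
  \label{eq:free}
  H_* E = \mb F_2[h_1,h_2,\dots] \otimes V, \qquad H_* F = \mb F_2[v,h_1,h_2,\dots] \otimes V',
\end{equation}
where every class in $V$ or $V'$ has degree $d$ and weight $w$ satisfying $d \geq w \geq 0$.

The subalgebra $\mb F_2[h_1,h_2,\dots]$ is the homology of the free $\mb E_2$-ring on $\alpha$. By the Nishida relations, the only nonzero dual Steenrod squares on its generators are
\begin{equation}
  \label{eq:nishida}
  \Sq_*^{2^l-1} h_j = h_{j-l}^{2^l}, \qquad 0 \leq l < j.
\end{equation}
We write $\mc A$ for the Steenrod algebra. The following result will be used twice.

\begin{thm}[\cite{Mah,BP}]
  \label{thm:browngitler}
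  Let $a$ be odd and positive, and let $D_k$ be the summand of arity $k$ in the free $\mb E_2$-ring $\Sigma^\infty_+\Omega^2 S^{a+2}$ on $S^a$. Then
  \[
    H^*(\Sigma^{-ka} D_k) \cong \mc A/\mc A\{\chi \Sq^i : i > k/2\}.
  \]
\end{thm}

\subsection{Killing the first few classes}

Set $\mu_j = 1 - 2^{-j-1}$, which is the ratio of degree to weight for $h_{j+1}$. For the rest of this section, tensor products of $E$-modules and their duals $D(-)$ are formed over $E$.

\begin{prop}
  \label{prop:koszul}
  There are $E$-modules $E = M_0 \to M_1 \to \cdots$ with the following properties.
  \begin{enumerate}
  \item The module $M_j$ has one cell of degree $2i$ and weight $2i$ for each $0 \leq i < 2^j$, and no others.
  \item The module $\mb F_2 \otimes M_j$ is the Koszul complex $(\mb F_2 \otimes E)/(h_1,\dots,h_j)$.
  \item The module $M_j$ vanishes below $(\mu_j,0)$. The modules $DM_j$ and $DM_j \otimes A/v$ vanish below $(\mu_j,1)$.
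  \end{enumerate}
\end{prop}

\begin{proof}
  Suppose that $M_j$ satisfies (1) and (2), so that
  \[
    H_* M_j = \mb F_2[h_{j+1},h_{j+2},\dots] \otimes V.
  \]
  A monomial of weight $w < 2^{j+2}$ involves at most one of the $h_i$, and so has degree at least $w-1$. Using the cells of $DM_j$, we find that $DM_j \otimes M_j$ is $(2^{j+1}-1)$-connective in weight $2^{j+1}$. By the Hurewicz theorem, the homology class $h_{j+1}\cdot \mathrm{id}$ is represented by a map
  \[
    \Sigma^{2^{j+1}-1} M_j(2^{j+1}) \to M_j.
  \]
  Its cofiber $M_{j+1}$ satisfies (1) and (2).

  The vanishing line for $M_j$ is visible in its homology. By \eqref{eq:free}, the module $M_j \otimes F/v$ has the same line. Koszul complexes are self-dual, so replacing $M_j$ by $DM_j$ lowers both degree and weight in homology by $2^{j+1}-2$. This changes the intercept by less than $1$. Finally, we pass from $F$ to $A$ using Proposition~\ref{prop:A} and Lemma~\ref{lem:tensor}.
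\end{proof}

\subsection{Torsion and localization}

Let $I_j$ be the fiber of $E \to M_j$. It has cells of degree $2i-1$ and weight $2i$ for $1 \leq i < 2^j$. We write $E/I_j^m$ for the cofiber of $I_j^{\otimes m} \to E$, which is an iterated extension of the modules $M_j \otimes I_j^{\otimes s}$ for $0 \leq s < m$.

\begin{defn}
  We define a cofiber sequence $\Gamma_j \to E \to L_j$ by
  \[
    \Gamma_j = \colim_m D(E/I_j^m), \qquad L_j = \colim_m\, (DI_j)^{\otimes m}.
  \]
  In particular, $\Gamma_0 = E$ and $L_0 = 0$.
\end{defn}

\begin{prop}
  \label{prop:gamma}
  These modules have the following properties.
  \begin{enumerate}
  \item The module $\Gamma_j$ lies in $\mc C_E(\mu,1)$ for all $\mu_j \leq \mu \leq 1$.
  \item The module $\Gamma_j \otimes A/v$ vanishes below $(\mu_j,1)$.
  \item Both $\Gamma_j$ and $L_j$ have finite type in each weight.
  \item We have $L_j \otimes M_j = 0$ and $L_j \otimes \Gamma_j = 0$,    so that $L_j$ is an idempotent $E$-algebra. For $j \geq 1$ there are cofiber sequences $\Gamma_{j-1} \otimes L_j \to L_j \to L_{j-1}$.
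  \end{enumerate}
\end{prop}

\begin{proof}
  Suppose that $\mu_j \leq \mu \leq 1$. The cells of $DM_j$ satisfy $d - \mu w \geq -1$, and those of $DI_j$ satisfy
  \[
    d - \mu w = 1 - 2i(1-\mu) \geq 2^{-j}.
  \]
  The module $\Gamma_j$ has an exhaustive filtration with quotients $DM_j \otimes (DI_j)^{\otimes m}$, so (1) and (2) follow from Lemma~\ref{lem:tensor} and Proposition~\ref{prop:koszul}. In a fixed weight the connectivity of these quotients tends to infinity with $m$, which gives (3).

  The same estimate applies to $M_j \otimes (DI_j)^{\otimes m}$. Thus $L_j$ annihilates $M_j$ and $DM_j$, and hence $\Gamma_j$. Since $M_j$ is the cofiber of a self-map of $M_{j-1}$, we also have $L_{j-1} \otimes \Gamma_j = 0$. Therefore $L_{j-1} \otimes L_j \simeq L_{j-1}$, which gives the cofiber sequences.
\end{proof}

The associated completion is
\[
  \Lambda_j X = \Hom_E(\Gamma_j,X) = \lim_m\, (E/I_j^m) \otimes X.
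\]
This is Bousfield localization with respect to $M_j$ \cite[\S 3.3]{HoPS}. It is lax symmetric monoidal, and $X \to \Lambda_j X$ becomes an equivalence after tensoring with $M_j$ or with $\Gamma_j$.

\subsection{Characteristic two}

\begin{prop}
  \label{prop:chartwo}
  For $j \geq 1$, we have $2 = 0$ in the graded ring $\Lambda_{j-1} L_j$.
\end{prop}

\begin{proof}
  Fix $m$ and let $T = (E/I_{j-1}^m) \otimes L_j$, which has finite type in each weight. We will show that each $T^w$ is a sum of suspensions of $\mb F_2$. The groups $\pi_i T^0$ are then finite and killed by $2$, and the result follows by taking the limit over $m$.

  The classes $h_1,\dots,h_{j-1}$ act nilpotently on $H_*(M_{j-1} \otimes L_j)$. The class $h_j$ acts invertibly there, because $M_j \otimes L_j = 0$. Since $T$ is a finite extension of shifts of $M_{j-1} \otimes L_j$, both statements also hold for $H_* T$.

  Let $\mc H = \mc A(n)$ be one of the standard finite sub-Hopf algebras of $\mc A$, and let $\omega$ be its top class. We let $\mc H$ act on homology on the left, using the conjugation. By Theorem~\ref{thm:browngitler}, for large $k$ there is a polynomial $y$ in the $h_i$ with $\omega y = h_1^k$. By \eqref{eq:nishida}, the substitution $h_i \mapsto h_{i+j-1}$ commutes with Steenrod operations modulo the invariant ideal $(h_1,\dots,h_{j-1})$. It carries $y$ to a class $y' \in H_* E$ with
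  \[
    \omega y' \equiv h_j^k \mod (h_1,\dots,h_{j-1}).
  \]
  Thus $\omega y'$ acts invertibly on $H_* T$. On the other hand, this action is a composite of $\mc H$-linear maps
  \[
    H_* T \xrightarrow{\omega \otimes 1} \mc H \otimes H_* T \xrightarrow{y' \otimes 1} H_* E \otimes H_* T \to H_* T,
  \]
  and $\mc H \otimes H_* T$ is free. Hence each $H_*(T^w)$ is free over $\mc H$, and so is its dual.

  A bounded below $\mc A$-module that is free over every $\mc A(n)$ is free over $\mc A$ \cite{AM}. An $\mc A$-basis of $H^*(T^w)$ now gives the required splitting of $T^w$.
\end{proof}

\section{Adams towers}
\label{sec:adams}

Let $X(n)$ be the Thom spectrum over $\Omega SU(n)$. It is an $\mb E_2$-ring, and $X(1) = \mb S$. For $R = X(n+1)$ with $n \geq 1$, let $I_R$ be the fiber of $\mb S \to R$, which is $1$-connective.

\begin{defn}
  We write $g_R(d)$ for the least $s$ such that $I_R^{\otimes s} \to \tau_{\leq d}\mb S$ is null.
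\end{defn}

\begin{thm}
  \label{thm:curve}
  We have $g_{X(4)}(d) = O(d/\log^3 d)$.
\end{thm}

The next two subsections prove this. Throughout them $n$ is $1$ or $3$, and $R = X(n+1)$.

\subsection{Intermediate Thom spectra}

We first recall the spectra $G_k$ of \cite{DHS}. The principal fibration
\[
  \Omega SU(n) \to \Omega SU(n+1) \to \Omega S^{2n+1}
\]
expresses $R$ as the colimit of a local system of $X(n)$-modules on $\Omega S^{2n+1}$, with fiber $X(n)$. Set $m = n2^k$, and push this system forward along the $k$-fold composite of James--Hopf maps $\Omega S^{2n+1} \to \Omega S^{2m+1}$. The fiber of the new system is $G_k$. It is the Thom spectrum over the part of $\Omega SU(n+1)$ lying above the James stage $J_{2^k-1}S^{2n}$.

By construction, $G_0 = X(n)$, and $G_k$ has an $X(n)$-linear action of the ring spectrum $\Sigma^\infty_+\Omega^2 S^{2m+1}$. Let
\[
  f_k\co \Sigma^{2m-1}G_k \to G_k
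\]
be the action of the generator. The fiber of the next James--Hopf map is $2$-locally $S^{2m}$, and so $G_{k+1}$ is the cofiber of $f_k$. In particular, $G_k$ has one $X(n)$-cell in each dimension $2ni$ with $0 \leq i < 2^k$, and $H_* G_k$ is concentrated in even degrees.

\begin{lem}
  \label{lem:selfmap}
  The map $f_k^{8m+1}$ is null. Consequently, $G_k$ is a retract of an iterated extension of at most $2^{k+5}$ nonnegative suspensions of $G_{k+1}$.
\end{lem}

\begin{proof}
  Let $T = \Sigma^{-8m(2m-1)}D_{8m}$ be the summand of $\Sigma^\infty_+\Omega^2S^{2m+1}$ from Theorem~\ref{thm:browngitler}, with bottom cell $\iota\co \mb S \to T$. Up to suspension, $f_k^{8m}$ factors through $\iota \otimes G_k$. Therefore $f_k^{8m+1}$ factors through the $X(n)$-linear map
  \[
    \iota \otimes f_k\co \Sigma^{2m-1}G_k \to T \otimes G_k.
  \]
  The source has cells in odd dimensions less than $4m$. The fiber of $T \to \mb F_2$ is $4m$-connective, so in this range the homotopy of the target is $H_* G_k$, which is even. Hence the map is null.

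  It follows that $G_k$ is a retract of the cofiber of $f_k^{8m+1}$. Since $8m+1 \leq 2^{k+5}$, this proves the second statement.
\end{proof}

The next lemma is from \cite[\S 2]{DHS}. We recall the argument because we need the intercept.

\begin{lem}
  \label{lem:line}
  If $Y$ is $c$-connective and of finite type, then the $R$-based Adams spectral sequence for $G_k \otimes Y$ has $E_2^{s,t} = 0$ for $t < 2ms + c$.
\end{lem}

\begin{proof}
  The Hopf algebroid $R_* R$ splits as $R_* \otimes \mc B$, where $\mc B = \mb Z_{(2)}[b_1,\dots,b_n]$ is the Hopf algebra of truncated power series under composition and $|b_i| = 2i$. Moreover, $R_* G_k = R_* \otimes \mc B_k$, where $\mc B_k$ is spanned by the monomials in which $b_n$ has exponent less than $2^k$. The $E_2$-term is therefore
  \[
    \Cotor_{\mc B}(\mb Z_{(2)}, \mc B_k \otimes R_* Y).
  \]
  By filtering $R_* Y$ by degree and applying Nakayama's lemma, we reduce to the case in which $R_* Y$ is replaced by $\mb F_2$ and $c = 0$. Change of rings then identifies this group with
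  \[
    \Cotor_{\mb F_2[b_n]}\big(\mb F_2, \langle 1, b_n, \dots, b_n^{2^k-1}\rangle\big),
  \]
  where $b_n$ is primitive. Additively, this is a polynomial algebra on the classes $[b_n^{2^l}]$ for $l \geq k$. Each of these has $s=1$ and $t \geq 2m$.
\end{proof}

\subsection{Lag}

Fix positive integers $d$ and $j$, and set $s_0 = \lceil d/2^j \rceil$ and $\rho(j) = 2^{j(j+4)}$.

\begin{defn}
  A spectrum $Y$ has \emph{lag at most $k$} if the map
  \[
    [K, I_R^{\otimes (s+k)} \otimes Y] \to [K, I_R^{\otimes s} \otimes Y]
  \]
  is zero for all $s \geq s_0$ and all finite spectra $K$ of dimension at most $d$.
\end{defn}

A bound on lag passes to retracts, and such bounds add in extensions. A $(d+1)$-connective spectrum has lag $0$. If $\mb S$ has lag at most $k$, then taking $K$ to be the $d$-skeleton of $I_R^{\otimes(s_0+k)}$ shows that $g_R(d) \leq s_0 + k$.

\begin{lem}
  \label{lem:lag}
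  If $Y$ is connective and of finite type, then $X(n) \otimes Y$ has lag at most $\rho(j)$.
\end{lem}

\begin{proof}
  We have $\prod_{k<j}2^{k+5} \leq \rho(j)$. By Lemma~\ref{lem:selfmap}, it suffices to show that $G_j \otimes Y$ has lag at most $1$ for every such $Y$.

  Write $Y_s = I_R^{\otimes s} \otimes G_j \otimes Y \otimes DK$. By Lemma~\ref{lem:line}, the $E_2$-term of this tower vanishes in stem $0$ and in filtrations greater than $s_0$. For $s \geq s_0$, a class in $\pi_0 Y_{s+1}$ can therefore be altered so that it lifts to $Y_{s+2}$, without changing its image in $\pi_0 Y_s$. Repeating this shows that the image lifts to every stage of the tower. The connectivity of the stages tends to infinity, so the image is zero.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:curve}]
  First take $n=1$. Lemma~\ref{lem:lag} gives $g_{X(2)}(d) \leq \lceil d/2^j\rceil + \rho(j)$. With $j = \lfloor \frac12\sqrt{\log d}\rfloor$, we find that
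  \[
    g_{X(2)}(d) = O\big(d \cdot 2^{-\frac12\sqrt{\log d}}\big).
  \]

  Now take $n=3$, and write $g = g_{X(2)}(d)$. The spectrum $X(2)$ is a $2$-local retract of $X(3)$ \cite[Theorem 6.5.1]{Rav}. The cofiber $Y$ of $I_{X(2)}^{\otimes g} \to \mb S$ is an extension of $g$ spectra of the form $X(2) \otimes I_{X(2)}^{\otimes s}$, so it has lag at most $g\rho(j)$.

  By the definition of $g$, the map $\mb S \to \tau_{\leq d}\mb S$ factors through $Y$. Thus $\mb S$ is a retract of $\mb S \times_{\tau_{\leq d}\mb S} Y$, which is an extension of $Y$ by $\tau_{\geq d+1}\mb S$. It follows that
  \[
    g_{X(4)}(d) \leq \lceil d/2^j \rceil + g_{X(2)}(d)\rho(j)
  \]
  for every $j$. If we take $j = \lceil 3\log\log d\rceil$, then $\rho(j) = 2^{O((\log\log d)^2)}$, and both terms are $O(d/\log^3 d)$.
\end{proof}

\subsection{The filtered ring of an Adams tower}

From now on $R = X(4)$. We define the d\'ecalage of its Adams tower by
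\[
  \Phi^w = \Tot\big(\tau_{\geq w} R^{\otimes(\bullet+1)}\big).
\]
This is commutative even though $R$ is not, a fact due to Patchkoria--Pstr\k{a}gowski \cite[\S 5.5]{PP}. We include a short proof.

\begin{prop}
  \label{prop:phi}
  The filtered spectrum $\Phi$ is a saturated filtered ring, and the projection $\Phi \to \tau_{\geq *}R$ is a map of $\Phi$-modules.
\end{prop}

\begin{proof}
  Let $\mc E$ be the full subcategory of spectra on the objects $R^{\otimes k}$, $k \geq 0$. Let $\mc P$ be the category of compact presheaves of spectra on $\mc E$, with the Day convolution and Yoneda functor $y$. The Whitehead tower is a lax symmetric monoidal functor on $\mc E$, and it extends to an exact lax symmetric monoidal functor $\Theta$ from $\mc P$ to filtered spectra.

  Consider the pro-object $Q = \{\Tot_k\, y(R)^{\otimes(\bullet+1)}\}_k$ of $\mc P$. The map $M \to M \otimes Q$ is an equivalence when $M = y(R)$, because the cosimplicial object is then split. It is therefore an equivalence throughout the thick ideal generated by $y(R)$. This ideal contains each term of $Q$, so $Q \to Q \otimes Q$ is an equivalence.

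  By \cite[\S 4.8.2]{HA}, $Q$ is a commutative algebra and $Q \to y(R)$ is a map of $Q$-modules. Applying $\Theta$ and taking the limit gives the required structures.

  For $w \leq 0$ we have $\Phi^w = \Tot R^{\otimes(\bullet+1)} = \mb S$, which gives the map to $\cS$. The cofiber of $\Phi^w \to \mb S$ is $\Tot(\tau_{<w}R^{\otimes(\bullet+1)})$. This has no homotopy in degrees $w$ and above, so $\Phi$ is saturated.
\end{proof}

\begin{lem}
  \label{lem:back}
  If $w \leq d$ and $m \geq g_R(d)$, then $\tau_{\geq w}\mb S \to \tau_{\geq w-m}\mb S$ factors through $\tau_{\geq w}\mb S \to \Phi^w$.
\end{lem}

\begin{proof}
  The map $\mb S \to \tau_{<w-m}\mb S$ factors through the cofiber of $I_R^{\otimes m} \to \mb S$, which is $\Tot_{m-1}R^{\otimes(\bullet+1)}$. Its restriction to $\Phi^w$ therefore factors through $\Tot_{m-1}(\tau_{\geq w}R^{\otimes(\bullet+1)})$. This spectrum is $(w-m+1)$-connective, so the restriction is null.

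  Hence $\Phi^w \to \mb S$ lifts to $\tau_{\geq w-m}\mb S$. On $\tau_{\geq w}\mb S$ such a lift is unique, so it restricts to the canonical map.
\end{proof}

\begin{lem}
  \label{lem:low}
  The map $\pi_1\Phi^2 \to \pi_1\mb S$ is an isomorphism, $\Phi^4$ is $2$-connective with $2\pi_2\Phi^4 = 0$, and $\pi_4\Phi^6 = 0$.
\end{lem}

\begin{proof}
  The map $X(4) \to MU$ is $7$-connected. On the $s$th layer of the $\Tot$-tower defining $\Phi^w$, it induces a map that is $7$-connected for $s=0$ and $(s+5)$-connected for $s \geq 1$. We may therefore replace $R$ by $MU$. The spectral sequence for $\pi_*\Phi^w$ is then the part $t \geq w$ of the Adams--Novikov spectral sequence.

  In stems at most $4$, the nonzero groups of the Adams--Novikov $E_2$-term are $E_2^{0,0}$, $E_2^{1,4}$, and the groups $E_2^{s,2s} = \mb Z/2\{\alpha_1^s\}$. There is a differential $d_3\alpha_3 = \alpha_1^4$ with $\alpha_3 \in E_2^{1,6}$ \cite[\S 4.4]{Rav}. All three statements follow.
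\end{proof}

\section{The cost of nilpotence}
\label{sec:nilpotence}

By Lemma~\ref{lem:low}, the image of $\alpha$ in $\pi_1\mb S$ lifts to $\pi_1\Phi^2$. Since $E$ is free, the ring map $E \to \cS$ factors through $\Phi$ as well as through $A$. We fix such a factorization.

\subsection{A relation in homology}

\begin{prop}
  \label{prop:relation}
  In $H_*\Phi$ we have $\tau^2h_i^4 = 0$ for all $i \geq 1$.
\end{prop}

\begin{proof}
  Since $2\alpha = 0$ in $\pi_1\Phi^2$, there is a class $y \in H_2\Phi^2$ with $\Sq^1_* y = h_1$. The class
  \[
    z = h_2 + h_1y \in H_3\Phi^4
  \]
  satisfies $\Sq^1_* z = 0$ by \eqref{eq:nishida}. By Lemma~\ref{lem:low}, the spectrum $\tau_{\leq 2}\Phi^4$ is a sum of copies of $\Sigma^2\mb F_2$, so $\Sq^1_*$ is injective on its third homology group. Therefore $z$ comes from $\tau_{\geq 3}\Phi^4$, and is spherical. Since $\pi_4\Phi^6 = 0$, we conclude that
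  \[
    h_1z = 0 \qquad\text{and}\qquad \tau^2h_1^4 = 0.
  \]

  Applying $Q_1$ to the first relation gives $h_2z^2 + h_1^2Q_1z = 0$. Multiplying by $z$ gives $h_2z^3 = 0$, and so $z^4 = (h_2 + h_1y)z^3 = 0$.

  Let $\mathfrak n$ be the homogeneous ideal of classes with vanishing fourth power. It is closed under $Q_1$, because $(Q_1a)^4 = Q_4(a^4)$. The ideal $(h_1) + \mathfrak n$ contains $h_2 = h_1y + z$. It too is closed under $Q_1$, because $Q_1(h_1c) = h_2c^2 + h_1^2Q_1c$. Therefore it contains every $h_i$, and $h_i^4$ is a multiple of $h_1^4$.
\end{proof}

\subsection{Transporting the relation}

\begin{prop}
  \label{prop:transport}
  There are integers $k_i \geq 0$, with $k_i = O(2^i/i^2)$, such that $\tau^{k_i}h_i^4 = 0$ in $H_*A$.
\end{prop}

\begin{proof}
  Let $W = 2^{i+2}$ be the weight of $h_i^4$. We always have $\tau^Wh_i^4 = 0$, because $A^0 = \mb S$ has no homology in positive degrees. We may therefore assume that $i$ is large. Choose $j$ with $i^2 \leq 2^j < 2i^2$, and let $m = W/2^j$. By Theorem~\ref{thm:curve}, we have $m \geq g_R(2W)$. We will show that $k_i = 3m$ works.

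  For an $E$-module $M$, the filtered spectrum $M \otimes_E \cS$ is constant, and we write $|M|$ for its value. The $E$-linear map
  \[
    I_j \to E \to \Phi \to \tau_{\geq *}R
  \]
  is null, because every cell of $I_j$ has degree less than its weight. Hence $|I_j| \to \mb S$ lifts to $I_R$. The complex $|I_j|^{\otimes m}$ has dimension less than $2W$, so its map to $\mb S$ is null. It follows that $E \to \cS$ extends over $Z = E/I_j^m$.

  The relative cells of $E \to Z$ satisfy $d = w-m+1$. By Lemma~\ref{lem:saturated}(2), our map $Z \to \cS$ lifts to maps
  \[
    Z \to A(m) \qquad\text{and}\qquad Z \to \Phi(m),
  \]
  each of which restricts to $\tau^m$ on $E$.

  Now $Z$ is an extension of the modules $M_j \otimes_E I_j^{\otimes s}$ with $s<m$, so it vanishes below $(\mu_j,m)$. In particular, $Z^W$ is $w$-connective for $w = W-2m$. The map $Z^W \to \mb S$ thus lifts uniquely to $\tau_{\geq w}\mb S$. Let $\xi \in H_*(\tau_{\geq w}\mb S)$ be the image of $h_i^4$. By Lemma~\ref{lem:saturated}(1), $\xi$ maps to $\tau^{2m}h_i^4$ both in $H_*A^w$ and in $H_*\Phi^w$.

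  The second of these classes is zero by Proposition~\ref{prop:relation}. By Lemma~\ref{lem:back}, $\xi$ maps to zero in $H_*(\tau_{\geq w-m}\mb S)$. Its image $\tau^{3m}h_i^4$ in $H_*A^{w-m}$ is therefore zero.
\end{proof}

\subsection{From homology to homotopy}

Set $\kappa_j = k_1 + \dots + k_j$. Then
\begin{equation}
  \label{eq:summable}
  \sum_{j \geq 1}\frac{\kappa_j}{2^j} = 2\sum_{i \geq 1}\frac{k_i}{2^i} < \infty.
\end{equation}

\begin{thm}
  \label{thm:cost}
  We have $\tau^{\kappa_j} = 0$ in the homotopy of the ring $L_j \otimes_E A$.
\end{thm}

\begin{proof}
  By induction and the cofiber sequences of Proposition~\ref{prop:gamma}, it suffices to show that $\tau^{k_j}$ annihilates the homotopy of $\Gamma_{j-1} \otimes_E L_j \otimes_E A$. This is a module over the ring
  \[
    P = \Lambda_{j-1}(L_j \otimes_E A),
  \]
  so it suffices to show that $\tau^{k_j} = 0$ in $\pi_*P$.

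  By Proposition~\ref{prop:chartwo} we have $2 = 0$ in $P$. The Hopkins--Mahowald theorem states that $\mb F_2$ is the free $\mb E_2$-ring with $2=0$ \cite[\S 4]{MNN}, so there is a unital map $\mb F_2 \to P^0$. Hence $P \to \mb F_2 \otimes P$ has an $E$-linear retraction. Since $P$ is complete, so does the map
  \[
    P \to P' = \Lambda_{j-1}(\mb F_2 \otimes P).
  \]

  The module $P'/h_j$ is complete, and
  \[
    M_{j-1} \otimes_E P'/h_j \simeq \mb F_2 \otimes (M_j \otimes_E L_j \otimes_E A) = 0.
  \]
  Therefore $P'/h_j = 0$, which means that $h_j$ is a unit in $\pi_*P'$. Since $P'$ is an algebra over $\mb F_2 \otimes A$, Proposition~\ref{prop:transport} shows that $\tau^{k_j}$ vanishes in $\pi_*P'$. By the retraction, it vanishes in $\pi_*P$.
\end{proof}

\begin{cor}
  \label{cor:factor}
  The $A$-module map $A \to \cS$ factors through $\Gamma_j \otimes_E A(\kappa_j)$.
\end{cor}

\begin{proof}
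  It factors through $\tau^{\kappa_j}\co A \to A(\kappa_j)$, and this map lifts to the fiber of $A(\kappa_j) \to L_j \otimes_E A(\kappa_j)$ by Theorem~\ref{thm:cost}.
\end{proof}

\section{Vanishing lines in each arity}
\label{sec:arity}

We now add a second grading, by nonnegative integers $r$, which we call \emph{arity}. We write $A[t]$ and $\cS[t]$ for the rings that are equal to $A$ and $\cS$, respectively, in every arity.

\begin{prop}
  \label{prop:B}
  There is a constant $c_2 \geq 0$ and a factorization $A[t] \to B \to \cS[t]$ of arity-graded filtered rings with the following property. For all $r \geq 1$ and $w \geq 0$, the spectrum $(B_r/v)^w$ is
  \[
    \Big(\big(1-\tfrac{1}{4r}\big)w - c_2r\Big)\text{-connective}.
  \]
\end{prop}

\begin{proof}
  For $j \geq 0$, let $Z_j = \Gamma_{j+2} \otimes_E A(\kappa_{j+2})$, and let $N_j$ be the fiber of the map $A \to Z_j$ from Corollary~\ref{cor:factor}. The composite $N_j \to A \to \cS$ is null. By Proposition~\ref{prop:gamma}, the module $\Sigma N_j$ lies in $\mc C_A(\mu,\kappa_{j+2}+1)$ for $\mu_{j+2} \leq \mu \leq 1$, and $Z_j/v$ vanishes below $(\mu_{j+2},\kappa_{j+2}+1)$.

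  Define rings $B^{(j)}$ by
  \[
    B^{(0)} = A[t], \qquad B^{(j+1)} = B^{(j)} \modmod \big(B^{(j)}_{\geq 2^j} \otimes_A N_j\big),
  \]
  where $B^{(j)}_{\geq 2^j}$ is the submodule of arities at least $2^j$. The nullhomotopies of $N_j \to \cS$ give compatible ring maps $B^{(j)} \to \cS[t]$. Let $B$ be the colimit.

  The module $B^{(j+1)}$ has a filtration whose $i$th quotient is
  \begin{equation}
    \label{eq:layers}
    \Big( (B^{(j)}_{\geq 2^j})^{\otimes_{B^{(j)}} i} \otimes_A (\Sigma N_j)^{\otimes_A i} \Big)_{h\Sigma_i}.
  \end{equation}
  This is zero in arities less than $i2^j$. Thus the passage to $B^{(j+1)}$ changes nothing in arities less than $2^j$, and
  \begin{equation}
    \label{eq:Br}
    B_r \simeq B^{(j)}_r \otimes_A Z_j \qquad\text{for } 2^j \leq r < 2^{j+1}.
  \end{equation}

  Let $a_0 = 0$ and $a_{j+1} = a_j + (\kappa_{j+2}+1)/2^j$. By \eqref{eq:summable}, these numbers have a finite limit $c_2$. We claim that
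  \[
    B^{(j)}_r \in \mc C_A(\mu,a_jr) \qquad\text{for all } r \geq 0 \text{ and } \mu_{j+2} \leq \mu \leq 1.
  \]
  This is clear for $j=0$. Suppose that it holds for $j$. By the bar construction, the first factor in \eqref{eq:layers} is, in arity $r$, a colimit of tensor products over $A$ of modules $B^{(j)}_{r'}$ whose arities sum to $r$. It therefore lies in $\mc C_A(\mu,a_jr)$. The second factor adds $i(\kappa_{j+2}+1)$ to the intercept, and only terms with $i \leq r/2^j$ occur. This proves the claim for $j+1$.

  By \eqref{eq:Br} and Lemma~\ref{lem:tensor}, for $2^j \leq r < 2^{j+1}$ the module $B_r/v$ vanishes below
  \[
    (\mu_{j+2},\; a_jr + \kappa_{j+2} + 1).
  \]
  This intercept is at most $c_2r$, and $\mu_{j+2} = 1-2^{-j-3} \geq 1-\frac{1}{4r}$.
\end{proof}

\section{Moore spectra}
\label{sec:moore}

Let $\mb S[z] = \Sigma^\infty_+\mb N$.

\begin{thm}
  \label{thm:main}
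  There is a constant $C$ with the following property. For all $n \geq 1$ and $q \geq n + C$, there is a map of $\mb E_{n+1}$-rings $\mb S[z] \to \mb S_{(2)}$ sending $z$ to $2^q$, and the Moore spectrum $\mb S/2^q$ admits the structure of an $\mb E_n$-ring.
\end{thm}

\subsection{Cells of a polynomial ring}

We place $z$ in arity $1$. For $r \geq 2$, let $e(r)$ be the $2$-adic valuation of $r(r-1)$.

\begin{prop}
  \label{prop:cells}
  Let $N \geq 3$ be odd. As an arity-graded $\mb E_N$-ring, $\mb S[z]$ is the colimit of a sequence $P^{(1)} \to P^{(2)} \to \cdots$ with the following properties.
  \begin{enumerate}
  \item The ring $P^{(1)}$ is free on $z$.
  \item For $r \geq 2$, the ring $P^{(r)}$ is formed from $P^{(r-1)}$ by coning off, in $\mb E_N$-rings, a map from a finite spectrum $K_r$ in arity $r$.
  \item The spectrum $K_r$ has dimension less than $N(r-1)$, and its integral homology is killed by $2^{e(r)}$.
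  \end{enumerate}
\end{prop}

\begin{proof}
  By \cite[Appendix A]{Bur}, any nonnegatively graded $\mb E_N$-ring that equals $\mb S$ in arity $0$ is built by coning off one spectrum in each arity $r \geq 1$. That spectrum is the $(N+1)$-fold desuspension of the arity $r$ part of the $N$-fold bar construction.

  For an augmented commutative ring, this bar construction is the tensor with the pointed space $S^N$. Computing it on a simplicial model of $S^N$, we find for $\mb S[z]$ that
  \[
    K_r = \Sigma^{-N-1}\Sigma^\infty (S^N)^{\wedge r}/\Sigma_r,
  \]
  where the orbits are strict. This gives (1), (2), and the bound on dimension.

  The reduced integral homology of $(S^N)^{\wedge 2}/\Sigma_2 \simeq \Sigma^{N+1}\mb{RP}^{N-1}$ is killed by $2$, because $N$ is odd. By the K\"unneth formula, the same is true of
  \[
    (S^N)^{\wedge r}/(\Sigma_2 \times \Sigma_{r-2}).
  \]
  The transfer for orbit spaces shows that multiplication by $\binom r2$ on the homology of $(S^N)^{\wedge r}/\Sigma_r$ factors through the homology of this space. Hence $r(r-1)$ acts as zero.
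\end{proof}

\subsection{How far to look ahead}

The following count is of the kind used in Siegel's linearization theorem \cite{Sie}.

\begin{lem}
  \label{lem:count}
  There is a function $\ell\co \mb N \to \mb N$ such that $\ell(0) = \ell(1) = 0$, $\ell(r) \leq 4c_1r$, and
  \[
    \ell(a+b) \geq \ell(a) + \ell(b) + c_1e(a+b) \qquad\text{for all } a,b \geq 1.
  \]
\end{lem}

\begin{proof}
  For $k \geq 1$, define
  \[
    \varphi_k(r) =
    \begin{cases}
      0 & \text{if } r < 2^k,\\
      4\lfloor r/2^k\rfloor - 3 & \text{if } r \geq 2^k \text{ and } 2^k \mid r,\\
      4\lfloor r/2^k\rfloor - 2 & \text{otherwise},
    \end{cases}
  \]
  and set $\ell = c_1\sum_k \varphi_k$. The upper bound is clear.

  Let $r = a+b$ with $1 \leq a \leq b$. The integer $e(r)$ is the number of $k \geq 1$ such that $r$ is congruent to $0$ or $1$ modulo $2^k$. It therefore suffices to show that $\varphi_k(r) \geq \varphi_k(a) + \varphi_k(b)$ for all $k$, with strict inequality for these values of $k$. There are three cases.
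  \begin{itemize}
  \item If $a \geq 2^k$, then $\varphi_k(a) + \varphi_k(b) \leq 4\lfloor r/2^k\rfloor - 4 < \varphi_k(r)$.
  \item If $b < 2^k$, then $\varphi_k(a) + \varphi_k(b) = 0$. The congruence forces $r \geq 2^k$, and then $\varphi_k(r) \geq 1$.
  \item If $a < 2^k \leq b$, then $\varphi_k(a) = 0$. If $\lfloor r/2^k\rfloor > \lfloor b/2^k\rfloor$, then $\varphi_k(r) > \varphi_k(b)$. Otherwise $r$ has a larger residue than $b$, so $2^k \nmid r$ and $\varphi_k(r) \geq \varphi_k(b)$. In this situation $r \equiv 1$ forces $b \equiv 0$, and the inequality is strict.\qedhere
  \end{itemize}
\end{proof}

\subsection{Obstruction theory}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
  Let $C = 4c_1 + 2c_2 + 2$, and let $N$ be whichever of $n+1$ and $n+2$ is odd. Our hypothesis gives
  \[
    q - 4c_1 \geq N + 2c_2.
  \]

  Suppose that $\lambda\co \mb N \to \mb N$ is superadditive, with $\lambda(0) = 0$. Then $r \mapsto qr - \lambda(r)$ is a lax symmetric monoidal functor from the discrete monoid $\mb N$ to the poset $(\mb Z,\geq)$. The ring $B$ of Proposition~\ref{prop:B} therefore gives an arity-graded ring $B[\lambda]$ over $\mb S[t]$, with
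  \[
    B[\lambda]_r = B_r^{\,qr-\lambda(r)}.
  \]
  An inequality $\lambda' \leq \lambda$ gives a ring map $B[\lambda'] \to B[\lambda]$, which is a power of $\tau$ in each arity.

  Let $\ell$ be the function of Lemma~\ref{lem:count}. The class $v^qt \in \pi_0B_1^q$ defines a map of $\mb E_N$-rings $P^{(1)} \to B[\ell]$. Suppose that it has been extended over $P^{(r-1)}$. The obstruction to extending it over $P^{(r)}$ is a class
  \[
    \theta \in [K_r, B_r^{w_0}], \qquad w_0 = qr - \ell(r).
  \]

  We first show that $\theta$ comes from an earlier stage of the filtration. Let $\ell'$ agree with $\ell$ except that $\ell'(r) = \ell(r) - c_1e(r)$. By Lemma~\ref{lem:count}, $\ell'$ is still superadditive. The map $B[\ell'] \to B[\ell]$ is an equivalence in arities less than $r$, and all cells of $P^{(r-1)}$ lie in those arities. Hence our map lifts to $P^{(r-1)} \to B[\ell']$, and $\theta$ lies in the image of
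  \[
    \tau^{c_1e(r)}\co [K_r,B_r^{w_0+c_1e(r)}] \to [K_r,B_r^{w_0}].
  \]

  We now show that this image is zero. We have $w_0 \geq (N+2c_2)r$. For $w \geq w_0$, Proposition~\ref{prop:B} shows that the connectivity of $(B_r/v)^w$ is at least
  \[
    (N+2c_2)\big(r-\tfrac14\big) - c_2r \geq N(r-1).
  \]
  This exceeds the dimension of $K_r$, so $v\co [K_r,B_r^w] \to [K_r,B_r^{w+1}]$ is surjective for all $w \geq w_0$. By Propositions~\ref{prop:lookahead} and \ref{prop:cells}, the image is zero, and so $\theta = 0$.

  By induction we obtain maps of graded $\mb E_N$-rings $\mb S[z] \to B[\ell] \to \mb S[t]$ that send $z$ to $2^qt$. Forgetting the grading and setting $t=1$ gives an $\mb E_N$-map $\psi\co \mb S[z] \to \mb S$ with $\psi(z) = 2^q$.

  Extension of scalars along $\psi$ is an $\mb E_{N-1}$-monoidal functor \cite[\S 7.1.2]{HA}. It carries the commutative $\mb S[z]$-algebra $\mb S[z]/z$ to an $\mb E_{N-1}$-ring whose underlying spectrum is $\mb S/2^q$. Since $N-1 \geq n$, this completes the proof.
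\end{proof}

\end{document}
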